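\documentclass[11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\chr}{char}
\newcommand{\ab}{\mathrm{ab}}

\title{The Freiheitssatz for Nonsingular Systems of Equations\\ over Free Associative Algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the Freiheitssatz for nonsingular systems of equations over free associative algebras in any characteristic, an analogue of the Gerstenhaber--Rothaus theorem. Such a system has an exact solution for generic matrices of every large prime size.

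\medskip
\noindent\emph{Key words:} Freiheitssatz; free associative algebra; system of equations; generic matrices; skew field; restricted Lie algebra; equivariant Chow group

\smallskip
\noindent\emph{2020 Mathematics Subject Classification:} 16S10; 16S15; 15A24; 14C15; 17B50
\end{abstract}

\section{Introduction}

The Freiheitssatz of Magnus~\cite{Magnus} has two well-known extensions to groups with several defining relations. Gerstenhaber and Rothaus~\cite{GR} showed that $m$ equations in $m$ unknowns over a unitary group can be solved whenever the matrix of exponent sums is nonsingular. It follows that such a system imposes no relation on a free group of coefficients. Romanovskii~\cite{Rom} proved that in a group with $n$ generators and $m<n$ relations some $n-m$ of the generators are free. The first theorem needs a hypothesis on the abelianized relations, and in return it says which generators are free.

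The Lie versions of the theorems of Magnus and Romanovskii are due to Shirshov~\cite{Shirshov} and Kharlampovich~\cite{Khar}. For associative algebras, Makar-Limanov~\cite{ML} proved the one-relator Freiheitssatz in characteristic zero by constructing an algebraically closed skew field. (A proof for all fields was announced in the preprint~\cite{Pre}, which we do not use.) Recently Yan, Shen and Yang~\cite{YSY} showed that, over an algebraically closed field of characteristic zero, a nonconstant equation can be solved in matrices up to an error of small relative rank. Both \cite{ML} and \cite{YSY} use successive approximation for a single equation in a single unknown.

Less is known about systems. Relations with independent linear parts can be handled by power series or by lowest terms, as in the work of Dotsenko, Iyudu and Korytin~\cite{DIK}. Netzer and Thom~\cite{NT} solve certain matrix equations by a degree argument when the leading form is nondegenerate on matrices. The question considered here is whether, as for groups, a condition on the abelianized system alone is enough.

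All associative algebras below are unital, and $\Bbbk$ is an arbitrary field. Let $X=\{x_1,\dots,x_d\}$ and $Y=\{y_1,\dots,y_m\}$. We call a system $f_1,\dots,f_m\in\Bbbk\langle X,Y\rangle$ \emph{nonsingular} if, for some scalar values of $X$, the resulting commutative system in $Y$ has an isolated solution. The solution may have any multiplicity, and nothing is assumed about the terms lying in the commutator ideal.

We answer the question in the affirmative. For every nonsingular system, $\Bbbk\langle X\rangle$ embeds into $\Bbbk\langle X,Y\rangle/(f_1,\dots,f_m)$. Moreover, the system is solvable in a skew field containing $\Bbbk\langle X\rangle$, and it has an exact matrix solution for generic matrices $X$ of every large prime size (Theorem~\ref{th:main}). For a simple solution this is the setting of the implicit function theorem. The new case is that of a multiple solution, where a power series solution need not exist. In that case the statement about matrices appears to be new even for $m=1$.

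We also prove that if $s<d$ sums of commutators are added to the relations, then $d-s$ elements of $X$ stay free (Theorem~\ref{th:mixed}). This gives Romanovskii's statement for restricted Lie algebras, with no hypothesis on the relations (Corollary~\ref{cor:restricted}).

We do not prove Romanovskii's statement for arbitrary associative relations. The introduction of~\cite{DIK} attributes a result of that kind over finite fields to earlier work, whose precise scope we have not been able to check. A statement of that form neither specifies the free generators nor provides solutions in matrices or skew fields, so it would not contain Theorem~\ref{th:main}.

The main obstacle is that an isolated commutative solution need not be isolated among matrix solutions. For example, $y^2=0$ defines a variety of dimension about $\ell^2/2$ in the algebra of $\ell\times\ell$ matrices. A dimension count therefore does not show that the variety of solutions projects dominantly onto the coefficients. We get around this by using the action of the subgroup $(\mathbb Z/\ell)^2$ of $\mathrm{PGL}_\ell$, where $\ell$ is prime. The proof has three steps:
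\begin{enumerate}\itemsep=0pt
\item[(1)] we define \emph{essential} subvarieties by the nonvanishing of a multiplicity modulo~$\ell$;
\item[(2)] we show that an essential subvariety of positive dimension contains a curve of commutative solutions;
\item[(3)] we find a large essential variety of solutions and deduce from (2) that its projection to the coefficients loses no dimension.
\end{enumerate}

Several ingredients are known. Our multiplicity is a version, for a finite group, of the equivariant multiplicity of a torus fixed point~\cite{Brion}. Fixed point theorems based on Chow groups modulo $\ell$ were developed by Haution~\cite{Haution}. Reichstein and Youssin~\cite{RY} applied fixed points of finite abelian subgroups of $\mathrm{PGL}_n$ to equations in division algebras, and Klyachko and Thom~\cite{KT} used the cohomology of $\mathrm{PU}(\ell)$ modulo $\ell$ to solve equations over groups.

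\section{Generically solvable systems and the Freiheitssatz}\label{sec:systems}

A set of generators of an algebra is called \emph{free} if it freely generates a free subalgebra. If a set is free after an extension of the base field, then it was free before. So from now on, except in the statements of Section~\ref{sec:main}, the field $\Bbbk$ is algebraically closed. The image of $f\in\Bbbk\langle X,Y\rangle$ in $\Bbbk[X,Y]$ is denoted by $f^{\ab}$.

\begin{definition}
A system $f_1,\dots,f_m\in\Bbbk\langle X,Y\rangle$ is \emph{nonsingular} if there is a point $(a,b)\in\Bbbk^d\times\Bbbk^m$ such that $b$ is an isolated solution of
\[
f_1^{\ab}(a,Y)=\dots=f_m^{\ab}(a,Y)=0.
\]
We call $(a,b)$ a \emph{base point}. Its \emph{multiplicity} is the dimension of the localization at $b$ of $\Bbbk[Y]/(f_1^{\ab}(a,Y),\dots,f_m^{\ab}(a,Y))$. Over an arbitrary field, these terms refer to the algebraic closure. The empty system ($m=0$) is nonsingular, with multiplicity~$1$.
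\end{definition}

For example, let $p_1,\dots,p_m$ be nonconstant polynomials in one variable, and let $u_1,\dots,u_m$ be any elements of the ideal generated by $X$ and by all commutators. Then the system $p_j(y_j)=u_j$, $j=1,\dots,m$, is nonsingular. Already the equation $y^2=[x_1,x_2]$ has no solution in noncommutative power series, since $[x_1,x_2]$ is not the square of a linear form.

\begin{lemma}\label{lem:base}
Let $C\subseteq\Bbbk^{d+m}$ be the zero set of $f_1^{\ab},\dots,f_m^{\ab}$. The system is nonsingular if and only if $X$ is a transcendence basis of the function field of some irreducible component of $C$. If there is a base point of multiplicity $\mu$, then the first coordinates $a$ of the base points $(a,b)$ of multiplicity at most $\mu$ form a dense subset of $\Bbbk^d$.
\end{lemma}

\begin{proof}
For $(a,b)\in C$, let $\mathfrak m_b\subset\Bbbk[Y]$ be the maximal ideal of $b$, and put
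\[
\nu(a,b)=\dim\Bbbk[Y]/\bigl(f_1^{\ab}(a,Y),\dots,f_m^{\ab}(a,Y),\mathfrak m_b^{\mu+1}\bigr).
\]
By Nakayama's lemma, $\nu(a,b)\le\mu$ exactly when $(a,b)$ is a base point of multiplicity at most $\mu$. Since $\nu$ is the corank of a matrix depending polynomially on $(a,b)$, these points form an open subset $C_\mu$ of $C$. The projection $C_\mu\to\Bbbk^d$ has finite fibres, and every component of $C$ has dimension at least $d$ by Krull's theorem. Hence a component meeting $C_\mu$ has dimension $d$ and dominates $\Bbbk^d$.

Conversely, if $X$ is a transcendence basis on a component, then a general point of this component lies on no other component and is isolated in its fibre.
\end{proof}

\begin{definition}
A system is \emph{generically solvable in size $\ell$} if there is a nonempty Zariski open subset of $M_\ell(\Bbbk)^d$ such that, for all values of $X$ in this subset, the system has a solution in $M_\ell(\Bbbk)^m$.
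\end{definition}

A standard way to prove a Freiheitssatz is to solve the equations in algebras that violate any given identity; see~\cite{ML} and \cite[Section~2]{KMS}. We use the following form of this principle.

\begin{lemma}\label{lem:faithful}
Let $0\ne h\in\Bbbk\langle X\rangle$. For all large $\ell$, there are $\ell\times\ell$ matrices of trace zero on which $h$ does not vanish. Consequently, if a system is generically solvable in infinitely many sizes, then $(f_1,\dots,f_m)\cap\Bbbk\langle X\rangle=0$.
\end{lemma}

\begin{proof}
The element $h$ acts nontrivially on the finite-dimensional module $\Bbbk\langle X\rangle/(X)^{\deg h+1}$, and the $x_i$ act nilpotently. Adding summands on which $X$ acts as zero gives every larger size. On the other hand, if the system is generically solvable in size $\ell$, an element of $(f_1,\dots,f_m)\cap\Bbbk\langle X\rangle$ vanishes on a dense subset of $M_\ell(\Bbbk)^d$, hence everywhere.
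\end{proof}

\begin{remark}
Solvability of the commutative system is not enough for the Freiheitssatz, as the equations $y_1y_2=0$, $y_1y_2=[x_1,x_2]$ show. A singular equation need not be generically solvable in any size: $[x_1,y]=x_2$ forces $\tr x_2=0$. Finally, a nonsingular system need not be solvable for \emph{all} matrix values of $X$, as one sees from $(1-x_1)y=x_2$.
\end{remark}

\section{Essential subvarieties}\label{sec:essential}

In this section $\ell$ is a prime different from $\chr\Bbbk$, and $G=(\mathbb Z/\ell)^2$. Every $G$-module over $\Bbbk$ is a direct sum of one-dimensional ones. All schemes are quasi-projective over $\Bbbk$.

\subsection{Preliminaries on equivariant cycles}

A nonempty reduced $G$-scheme is \emph{$G$-irreducible} if $G$ permutes its irreducible components transitively. Every $G$-invariant cycle is an integral combination of $G$-irreducible closed subsets. A \emph{semi-invariant} is a function on which $G$ acts by a character. A nonzero rational semi-invariant on a $G$-irreducible scheme is nonzero on each component.

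For a $G$-scheme $W$, let $\Ch(W)$ be its $G$-equivariant Chow group tensored with $\mathbb F_\ell$. We need the following standard facts; see \cite[Section~2]{EG}, \cite[Chapters 2 and~6]{Fulton} and, for (C1), \cite{Totaro}.
\begin{itemize}
\item[(C1)] The ring $S=\Ch(\operatorname{Spec}\Bbbk)$ is the symmetric algebra over $\mathbb F_\ell$ of the character group of $G$, where a character is identified with its first Chern class. Thus $S$ is a polynomial ring in two variables, and in particular a domain. Each $\Ch(W)$ is an $S$-module.

\item[(C2)] An invariant cycle on $W$ has a class in $\Ch(W)$. A proper equivariant morphism induces an $S$-linear push-forward, compatible with the push-forward of cycles.

\item[(C3)] If $Z$ is $G$-irreducible and $\varphi$ is a nonzero rational semi-invariant on $Z$, then
\[
[\Div\varphi]=c(\varphi)[Z]\quad\text{in }\Ch(Z).
\]
Here $c(\varphi)\in S$ is the first Chern class of the equivariant line bundle of which $\varphi$ is an invariant section. By (C1), $c(\varphi)\ne0$ if the character of $\varphi$ is nontrivial.

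\item[(C4)] For an equivariant regular embedding $i\colon V_0\to V$ of codimension $N$ and a $G$-stable locally closed subscheme $W\subseteq V$, there is an $S$-linear refined Gysin map $i^!\colon\Ch(W)\to\Ch(W\cap V_0)$, which commutes with proper push-forward. If $W$ is equidimensional and $W\cap V_0$ is regularly embedded in $W$ with codimension $N$, then $i^![W]=[W\cap V_0]$.
\end{itemize}

Let $V$ be a finite-dimensional $G$-module and let $V_0=V^G$. The subspace $V_0$ is defined by independent linear forms $z_1,\dots,z_N$, which we choose to be semi-invariants. Their characters are nontrivial.

Call a $G$-stable locally closed subscheme $W\subseteq V$ \emph{admissible} if it contains no point of $V_0$ other than the origin. Then $\Ch(W\cap V_0)$ is either $S$ or zero, so (C4) gives an $S$-linear map
\[
\varepsilon\colon\Ch(W)\to S,
\]
compatible with closed embeddings of admissible subschemes.

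\begin{definition}
An admissible $G$-irreducible subscheme $Z\subseteq V$ is \emph{essential} if $\varepsilon[Z]\ne0$.
\end{definition}

An essential subvariety necessarily contains the origin.

\begin{lemma}\label{lem:start}
Let $e=\dim V_0$, and let $h_1,\dots,h_e$ be invariant polynomials on $V$. Suppose their restrictions to $V_0$ have an isolated common zero at the origin, of multiplicity $\mu$ prime to $\ell$. Then $h_1,\dots,h_e$ vanish on an essential subvariety of dimension $N$.
\end{lemma}

\begin{proof}
The $\dim V$ elements $h_1,\dots,h_e,z_1,\dots,z_N$ generate an ideal of colength $\mu$ in the regular local ring $\mathcal O_{V,0}$, so they form a regular sequence. From the zero scheme of $h_1,\dots,h_e$ remove the components that miss the origin and the nonzero points of $V_0$. Both removed sets are closed and $G$-stable. What remains is an admissible subscheme $W$ of pure dimension $N$. By (C4), $\varepsilon[W]=\mu\ne0$ in $S$. Hence one of the $G$-irreducible constituents of the cycle $[W]$ is essential.
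\end{proof}

\begin{lemma}\label{lem:cut}
Let $Z$ be essential, and let $\varphi$ be a polynomial semi-invariant with nontrivial character that does not vanish identically on $Z$. Then $\varphi$ vanishes on an essential closed subvariety $Z'\subset Z$ of dimension $\dim Z-1$.
\end{lemma}

\begin{proof}
By (C1) and (C3), $\varepsilon[\Div\varphi]=c(\varphi)\,\varepsilon[Z]\ne0$. So some $G$-irreducible constituent of $\Div\varphi$ is essential.
\end{proof}

\subsection{Fixed points and fixed curves}

The next lemma is a local form of the usual localization argument; compare~\cite{Haution}.

\begin{lemma}\label{lem:fixed}
Let $Z$ be essential, let $\widetilde Z$ be $G$-irreducible, and let $\sigma\colon\widetilde Z\to Z$ be a proper birational equivariant morphism. Then $G$ has a fixed point on $\widetilde Z$.
\end{lemma}

\begin{proof}
Suppose it has none. We show by induction on $\dim T$ that $\varepsilon(\sigma_*[T])=0$ for every $G$-irreducible closed subset $T\subseteq\widetilde Z$. The group $G$ acts nontrivially on $T$, hence on its ring of rational functions. So $T$ has a nonzero rational semi-invariant $\varphi$ with nontrivial character. The cycle $\Div\varphi$ is zero if $\dim T=0$, and in general is a combination of $G$-irreducible subsets of smaller dimension. Therefore
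\[
c(\varphi)\,\varepsilon(\sigma_*[T])=\varepsilon(\sigma_*[\Div\varphi])=0,
\]
and the claim follows because $S$ is a domain. For $T=\widetilde Z$ we get $\varepsilon[Z]=0$, a contradiction.
\end{proof}

\begin{corollary}\label{cor:fixed}
An essential subvariety $Z$ is irreducible. For every equivariant rational map from $Z$ to a projective $G$-variety, the closure of the image contains a fixed point.
\end{corollary}

\begin{proof}
The normalization of $Z$ has a fixed point. Its components are disjoint and permuted transitively, so there is only one. For the second statement, apply Lemma~\ref{lem:fixed} to the closure of the graph.
\end{proof}

\begin{proposition}\label{prop:curve}
An essential subvariety of positive dimension contains an irreducible curve through the origin that is fixed pointwise by a nontrivial element of $G$.
\end{proposition}

\begin{proof}
An essential subvariety of positive dimension does not lie in $V_0$, so some $z_i$ does not vanish identically on it. Applying Lemma~\ref{lem:cut} repeatedly, we reach an essential curve $C$. It is irreducible and contains the origin, and its normalization has a fixed point $q$.

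Let $(\mathcal O,\mathfrak m)$ be the local ring of $q$. The group $G$ acts on the line $\mathfrak m/\mathfrak m^2$ by a character. Since $G$ is not cyclic, this character has a nontrivial kernel $H$. Then $H$ acts trivially on every $\mathfrak m^j/\mathfrak m^{j+1}$. By complete reducibility it acts trivially on every $\mathcal O/\mathfrak m^j$, hence on $\mathcal O$, and hence on $C$.
\end{proof}

\section{Relations on essential families of matrices}\label{sec:matrices}

Keep the prime $\ell\ne\chr\Bbbk$. Put $M=M_\ell(\Bbbk)$ and choose a primitive $\ell$th root of unity $\zeta$. Let $P=\operatorname{diag}(1,\zeta,\dots,\zeta^{\ell-1})$, and let $Q$ be the cyclic permutation matrix with $PQ=\zeta QP$. The matrices
\[
E_\alpha=P^{\alpha_1}Q^{\alpha_2},\qquad \alpha=(\alpha_1,\alpha_2)\in G,
\]
form a basis of $M$, and $\tr E_\alpha=0$ for $\alpha\ne0$. The product $E_\alpha E_\beta$ is a nonzero multiple of $E_{\alpha+\beta}$, and
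\[
E_\alpha E_\beta=\zeta^{\langle\alpha,\beta\rangle}E_\beta E_\alpha,\qquad \langle\alpha,\beta\rangle=\alpha_1\beta_2-\alpha_2\beta_1.
\]
Let $\gamma\in G$ act on $M$ as conjugation by $E_\gamma$. Then the $E_\alpha$ are eigenvectors with pairwise distinct characters, and $M^G=\Bbbk$. For $\gamma\ne0$, the fixed algebra of $\gamma$ is generated by $E_\gamma$. Since $E_\gamma^\ell$ is a nonzero scalar, there is an isomorphism of algebras
\begin{equation}\label{eq:diagonal}
M^\gamma\cong\Bbbk\times\dots\times\Bbbk\quad(\ell\text{ factors}).
\end{equation}

We apply Section~\ref{sec:essential} to $V=M^{d+m}$, the space of matrix values of $(X,Y)$. Here $V_0$ consists of the scalar tuples, and $N=(d+m)(\ell^2-1)$. Let $\pi\colon V\to M^d$ be the projection to the values of $X$. Each $h\in\Bbbk\langle X,Y\rangle$ defines an equivariant map $V\to M$, which we write as
\begin{equation}\label{eq:coordinates}
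h=\sum_{\alpha\in G}h^{(\alpha)}E_\alpha.
\end{equation}
The polynomial $h^{(0)}=\ell^{-1}\tr h$ is invariant. The remaining $\ell^2-1$ polynomials $h^{(\alpha)}$ are semi-invariants with nontrivial characters.

For the rest of this section, $Z\subseteq V$ is essential, $K=\Bbbk(Z)$, and $D\subseteq M_\ell(K)$ is the algebra of equivariant rational maps from $Z$ to $M$.

\begin{proposition}\label{prop:skew}
The algebra $D$ is a skew field.
\end{proposition}

\begin{proof}
Suppose $u\in D$ has rank $j$ over $K$, where $0<j<\ell$. The map $z\mapsto\operatorname{im}u(z)$ is an equivariant rational map from $Z$ to the Grassmannian of $j$-planes in $\Bbbk^\ell$. This Grassmannian has no fixed point, since the $E_\gamma$ span $M$. That contradicts Corollary~\ref{cor:fixed}. So every nonzero $u\in D$ is invertible in $M_\ell(K)$, and its inverse is again equivariant.
\end{proof}

The remaining statements of this section are needed only for Theorem~\ref{th:mixed}. For $r\ge1$, let $\eta_r(\ell)$ be the largest proportion of elements of $G$ at which a nonzero linear combination of at most $r$ characters $G\to\Bbbk^*$ can vanish. Over the complex numbers, sharp estimates are given by the uncertainty principle~\cite{Meshulam}. The following crude one holds in any characteristic.

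\begin{lemma}\label{lem:zeros}
For fixed $r$, we have $\eta_r(\ell)\to0$ as $\ell\to\infty$.
\end{lemma}

\begin{proof}
Since $\eta_1=0$, it suffices to prove $\eta_r^2\le\eta_{r-1}+1/\ell$ for $r\ge2$. Let $\Phi=\sum_{i=1}^rc_i\chi_i$, where the $\chi_i$ are distinct, and let $\Omega$ be its zero set. We may assume that all $c_i\ne0$. If $\chi_1(\delta)\ne\chi_r(\delta)$, then
\[
\gamma\mapsto\Phi(\gamma+\delta)-\chi_r(\delta)\Phi(\gamma)
\]
is a nonzero combination of at most $r-1$ characters, and it vanishes on $\Omega\cap(\Omega-\delta)$. Exactly $\ell$ elements $\delta$ satisfy $\chi_1(\delta)=\chi_r(\delta)$. Hence
\[
|\Omega|^2=\sum_{\delta\in G}|\Omega\cap(\Omega-\delta)|\le\eta_{r-1}\ell^4+\ell^3.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:kernel}
Let $a_1,\dots,a_r,b_1,\dots,b_r\in D$, and suppose $\tau=\sum_ia_i\otimes b_i$ is nonzero in $M_\ell(K)\otimes_KM_\ell(K)$. Then the kernel of the operator $u\mapsto\sum_ia_iub_i$ on $M_\ell(K)$ has dimension at most $\eta_r(\ell)\ell^2$ over $K$.
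\end{lemma}

\begin{proof}
The tensor $\tau$ defines an equivariant rational map from $Z$ to $\mathbb P(M\otimes M)$. By Corollary~\ref{cor:fixed}, the closure of its image contains a fixed point $[\tau_0]$. As an eigenvector of $G$, the tensor $\tau_0$ has the form
\[
\tau_0=\sum_{\alpha\in G}c_\alpha E_\alpha\otimes E_{\delta-\alpha}
\]
for some $\delta\in G$. Its rank is the number of nonzero $c_\alpha$. Having rank at most $r$ is a closed condition on $M\otimes M$, so this number lies between $1$ and $r$.

Write $c_\alpha E_\alpha E_{\delta-\alpha}=c'_\alpha E_\delta$. The operator corresponding to $\tau_0$ sends $E_\gamma$ to
\[
\Bigl(\sum_\alpha c'_\alpha\zeta^{\langle\alpha,\gamma\rangle}\Bigr)E_\gamma E_\delta.
\]
Its kernel therefore has dimension at most $\eta_r(\ell)\ell^2$. The closure of the image of $Z$ is irreducible, and the dimension of the kernel is upper semicontinuous. So the same bound holds at the generic point.
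\end{proof}

\begin{proposition}\label{prop:relations}
Let $1\le t\le d$, let $L\ge1$, and let $r$ be the number of words of length at most $L$ in $X$. Suppose that for every $t$-element subset $T\subseteq X$ some nonzero element of $\Bbbk\langle T\rangle$ of degree at most $L$ vanishes on $Z$. Then
\[
\dim\pi(Z)\le(t-1)\ell^2+d\bigl(\eta_r(\ell)\ell^2+r\bigr).
\]
\end{proposition}

\begin{proof}
Let $F\subseteq K$ be the subfield generated over $\Bbbk$ by the entries of $x_1,\dots,x_d$. We regard words in $X$ as elements of $M_\ell(F)$. Since $\Bbbk$ is perfect, the $F$-space $\Delta=\Der_\Bbbk F$ has dimension $\dim\pi(Z)$. Derivations act on matrices entrywise. For $T\subseteq X$ put
\[
\Delta_T=\{\partial\in\Delta\mid\partial x=0\text{ for all }x\in T\},\qquad \rho(T)=\dim_F\Delta/\Delta_T.
\]
Then $\rho(X)=\dim\pi(Z)$ and $\rho(T)\le|T|\ell^2$. It is enough to show that every $T$ with $|T|\ge t$ contains an element $x$ such that
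\begin{equation}\label{eq:drop}
\rho(T)\le\rho(T\setminus\{x\})+\eta_r(\ell)\ell^2+r,
\end{equation}
because we may then remove elements from $X$ one at a time until $t-1$ remain.

Order the words in $T$ first by length and then lexicographically. Let $w$ be the first word that depends linearly over $F$ on the preceding ones. By the hypothesis, $w$ exists and has length at most $L$. It is not the empty word. There is a unique relation
\begin{equation}\label{eq:minimal}
\sum_{u\le w}c_uu=0,\qquad c_u\in F,\quad c_w=1.
\end{equation}
The words are equivariant maps, so uniqueness shows that the $c_u$ are $G$-invariant.

Let $x$ be the last letter of $w$. Applying $\partial\in\Delta_{T\setminus\{x\}}$ to \eqref{eq:minimal} gives
\begin{equation}\label{eq:derivative}
\sum_{u'xu''\le w}c_{u'xu''}\,u'(\partial x)u''=-\sum_{u<w}(\partial c_u)u.
\end{equation}
The words $u'$, $u''$ are shorter than $w$, and the words shorter than $w$ are linearly independent over $F$. Since $c_w=1$, the tensor $\sum c_{u'xu''}\,u'\otimes u''$ is nonzero. After we collect the terms with the same $u'$, it has the form required in Lemma~\ref{lem:kernel}. So the operator applied to $\partial x$ in \eqref{eq:derivative} has a kernel of dimension at most $\eta_r(\ell)\ell^2$.

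The right-hand side of \eqref{eq:derivative} lies in a fixed subspace of dimension at most $r$. Hence the map $\partial\mapsto\partial x$ on $\Delta_{T\setminus\{x\}}$ has rank at most $\eta_r(\ell)\ell^2+r$. Its kernel is $\Delta_T$, which proves \eqref{eq:drop}.
\end{proof}

\section{The Freiheitssatz for nonsingular systems}\label{sec:main}

By a \emph{sum of commutators} we mean an element $\sum_i[u_i,v_i]$, where $u_i,v_i\in\Bbbk\langle X,Y\rangle$ are arbitrary.

\begin{proposition}\label{prop:solutions}
Let $\Bbbk$ be algebraically closed, and let $\ell\ne\chr\Bbbk$ be a prime. Suppose the origin is a base point of the system $f_1,\dots,f_m$, of multiplicity prime to $\ell$. Let $g_1,\dots,g_s$, $0\le s\le d$, be sums of commutators. Then there is an essential subvariety $Z\subseteq M^{d+m}$ on which all $f_j$, all $g_j$ and all $\tr x_i$ vanish, and
\[
\dim\pi(Z)\ge(d-s)(\ell^2-1).
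\]
\end{proposition}

\begin{proof}
Consider the $d+m$ invariant polynomials $x_i^{(0)}$ and $f_j^{(0)}$, in the notation of \eqref{eq:coordinates}. Their restrictions to the space $V_0$ of scalar tuples are $x_i$ and $f_j^{\ab}$. By Lemma~\ref{lem:start}, they vanish on an essential subvariety of dimension $(d+m)(\ell^2-1)$.

Now go through the $(m+s)(\ell^2-1)$ semi-invariants $f_j^{(\alpha)}$ and $g_j^{(\alpha)}$ with $\alpha\ne0$. If the next one vanishes identically on the current subvariety, keep that subvariety. Otherwise apply Lemma~\ref{lem:cut}. We end with an essential subvariety $Z$ such that
\[
\dim Z\ge(d-s)(\ell^2-1).
\]
All $f_j$ and $\tr x_i$ vanish on $Z$. So do all $g_j$, because $g_j^{(0)}$ is identically zero.

It remains to prove that $\dim\pi(Z')=\dim Z'$ for every essential $Z'$ on which all $f_j$ and $\tr x_i$ vanish. We use induction on $\dim Z'$, the case of dimension zero being trivial.

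Let $\dim Z'>0$, and suppose first that all $x_i$ vanish on $Z'$. By Proposition~\ref{prop:curve}, for some $\gamma\ne0$ the system $f_j(0,Y)=0$, $j=1,\dots,m$, has an irreducible curve of solutions in $(M^\gamma)^m$ passing through the origin. By \eqref{eq:diagonal}, its set of solutions in $(M^\gamma)^m$ is the product of $\ell$ copies of its set of scalar solutions. The origin is isolated in this product, a contradiction.

Thus some $x_i^{(\alpha)}$ does not vanish identically on $Z'$, and $\alpha\ne0$ because $\tr x_i=0$. By Lemma~\ref{lem:cut}, $x_i^{(\alpha)}$ vanishes on an essential $Z''\subset Z'$ of dimension $\dim Z'-1$. The closure of $\pi(Z'')$ is a proper subset of the irreducible closure of $\pi(Z')$. By induction,
\[
\dim Z'-1=\dim\pi(Z'')\le\dim\pi(Z')-1.
\]
The opposite inequality is obvious.
\end{proof}

\begin{theorem}\label{th:main}
Let $\Bbbk$ be any field, and let $f_1,\dots,f_m\in\Bbbk\langle X,Y\rangle$ be a nonsingular system with a base point of multiplicity $\mu$. Then:
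\begin{enumerate}\itemsep=0pt
\item[$(1)$] over the algebraic closure of $\Bbbk$, the system is generically solvable in every prime size $\ell>\mu$, $\ell\ne\chr\Bbbk$;
\item[$(2)$] the Freiheitssatz holds, that is, $(f_1,\dots,f_m)\cap\Bbbk\langle X\rangle=0$;
\item[$(3)$] the system has a solution in a skew field containing $\Bbbk\langle X\rangle$.
\end{enumerate}
\end{theorem}

\begin{proof}
We may assume that $\Bbbk$ is algebraically closed. Let $M_0\subset M$ be the space of matrices of trace zero. Let $\Sigma\subseteq M^d$ be the set of values of $X$ for which the system has a solution in $M^m$. It is constructible by Chevalley's theorem.

Let $(a,b)$ be any base point of multiplicity at most $\mu$. This multiplicity is prime to $\ell$. Shift the variables by scalars so that $(a,b)$ becomes the origin, and apply Proposition~\ref{prop:solutions} with $s=0$. The set $\pi(Z)$ lies in $M_0^d$ and has dimension at least $d(\ell^2-1)$, so it is dense in $M_0^d$. In the original variables, this says that the closure of $\Sigma$ contains $a+M_0^d$. By Lemma~\ref{lem:base}, such points $a$ are dense in $\Bbbk^d$. Since $M=\Bbbk\oplus M_0$, the set $\Sigma$ is dense in $M^d$, and therefore contains a nonempty open set. This proves (1), and (2) follows by Lemma~\ref{lem:faithful}.

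For (3), shift one base point to the origin. For every large prime $\ell$, take $Z$ as above, and let $D_\ell$ be the skew field of Proposition~\ref{prop:skew}. Evaluation on $Z$ is a homomorphism $\Bbbk\langle X,Y\rangle\to D_\ell$ that kills all $f_j$. Since $\pi(Z)$ is dense in $M_0^d$, Lemma~\ref{lem:faithful} shows that each nonzero element of $\Bbbk\langle X\rangle$ has a nonzero image in $D_\ell$ for all large $\ell$. A nonprincipal ultraproduct of the $D_\ell$ is the required skew field.
\end{proof}

By Lemma~\ref{lem:base}, statement (2) can be put as follows.

\begin{corollary}
Let $A$ be an associative algebra with $n$ generators and $m$ defining relations. Suppose the zero set of the abelianized relations, over the algebraic closure, has an irreducible component of dimension $n-m$. Then any $n-m$ generators that are algebraically independent on this component are free in $A$.
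\end{corollary}

\begin{theorem}\label{th:mixed}
Let $\Bbbk$ be any field, let $f_1,\dots,f_m\in\Bbbk\langle X,Y\rangle$ be a nonsingular system, and let $g_1,\dots,g_s\in\Bbbk\langle X,Y\rangle$, $s<d$, be sums of commutators. Then some $d-s$ elements of $X$ are free in
\[
\Bbbk\langle X,Y\rangle/(f_1,\dots,f_m,g_1,\dots,g_s).
\]
\end{theorem}

\begin{proof}
Assume that $\Bbbk$ is algebraically closed, and shift a base point to the origin. The shift preserves both sums of commutators and the freeness of subsets of $X$.

Suppose every $(d-s)$-element subset of $X$ satisfies a nontrivial relation in the quotient. Choose one relation for each subset, let $L$ bound their degrees, and let $r$ be as in Proposition~\ref{prop:relations}. For every large prime $\ell$, these relations vanish on the variety $Z$ of Proposition~\ref{prop:solutions}. Hence
\[
(d-s)(\ell^2-1)\le\dim\pi(Z)\le(d-s-1)\ell^2+d\bigl(\eta_r(\ell)\ell^2+r\bigr).
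\]
The number $r$ does not depend on $\ell$. Dividing by $\ell^2$ and letting $\ell\to\infty$, we contradict Lemma~\ref{lem:zeros}.
\end{proof}

Every finite presentation of a restricted Lie algebra can be brought to the form used in Theorem~\ref{th:mixed}. A similar reduction of the power parts of the relations appears in~\cite{BO}.

\begin{corollary}\label{cor:restricted}
In a restricted Lie algebra with $n$ generators and $q<n$ defining relations, over any field of characteristic $p>0$, some $n-q$ of the generators freely generate a free restricted Lie subalgebra.
\end{corollary}

\begin{proof}
Realize the free restricted Lie algebra inside $R=\Bbbk\langle t_1,\dots,t_n\rangle$. It is spanned by the powers $w^{p^e}$ of Lie monomials $w$. The span $[R,R]$ of all commutators is closed under $p$th powers, by Jacobson's formula and the congruence $(uv)^p\equiv(vu)^p$ modulo $[R,R]$. So each relator has the form
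\[
h=\sum_{i,e}\lambda_{ie}t_i^{p^e}+g,\qquad g\in[R,R],
\]
and $h^{\ab}$ is the additive polynomial $\sum\lambda_{ie}t_i^{p^e}$.

For $i\ne j$, replacing a relator $h_i$ by $h_i-\lambda h_j^{p^e}$ does not change the restricted ideal of relations. If $h_i^{\ab}$ and $h_j^{\ab}$ both involve $t_1$, such a step lowers the degree in $t_1$ of one of them. So we may arrange that at most one abelianized relator involves $t_1$. Set that relator aside, if it exists, and repeat the procedure with the remaining relators and $t_2$, then $t_3$, and so on.

We obtain relators $f_1,\dots,f_m$ and indices $i_1<\dots<i_m$ such that $f_j^{\ab}$ involves $t_{i_j}$ and no earlier variable. The other $s=q-m$ relators lie in $[R,R]$. Put $Y=\{t_{i_1},\dots,t_{i_m}\}$, and let $X$ consist of the other $n-m$ variables. The additive system $f_j^{\ab}(0,Y)=0$ is triangular, so it has finitely many solutions, and zero is one of them. Thus $f_1,\dots,f_m$ is nonsingular.

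By Theorem~\ref{th:mixed}, there is a set $T$ of $(n-m)-s=n-q$ generators such that $\Bbbk\langle T\rangle$ meets the associative ideal generated by the relators trivially. That ideal contains the restricted ideal of relations, and $\Bbbk\langle T\rangle$ contains the free restricted Lie algebra on $T$.
\end{proof}

\end{document}
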